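\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Pmc}{\mathcal P}
\newcommand{\Omc}{\mathcal O}
\newcommand{\gf}{\mathfrak g}
\newcommand{\Bor}{\mathsf B}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Completely integrable systems on the character varieties of classical groups}
\author{Claude}
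\date{Autonomous unpublished manuscript}

\begin{abstract}
We associate to a pants decomposition of a compact oriented surface an explicit family of polynomial functions on the character variety of any real or complex classical group, with arbitrary conjugacy classes along the boundary. We prove that these functions Poisson commute for the Goldman symplectic form and that all of their level sets are isotropic. They therefore complete Goldman's commuting functions to a completely integrable system on every component of the smooth locus. For the compact classical groups this gives a real polarization of the moduli space of flat connections, extending the one studied by Jeffrey and Weitsman for $\SU(2)$. The proof adapts the tangent cocycles of Sun and Zhang to families of representations with a spectral parameter.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\geq 2$ with fundamental group $\Gamma$, and let $G$ be a semisimple Lie group. By the work of Atiyah and Bott \cite{AB} and Goldman \cite{Go84}, the smooth part of the \emph{character variety} $\Hom(\Gamma,G)/G$ is a symplectic manifold. When $G=\SU(n)$, it is a moduli space of stable vector bundles \cite{NS}. For suitable non-compact $G$, its components include the higher Teichm\"uller spaces.

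Goldman \cite{Go86} proved that the class functions of the holonomies along the curves of a pants decomposition Poisson commute. We call them \emph{Goldman functions}. When $\dim G=3$, they form a completely integrable system. On Teichm\"uller space this is the system of Fenchel-Nielsen lengths \cite{Wo}. For $\SU(2)$ it is the real polarization of Weitsman \cite{We} and Jeffrey-Weitsman \cite{JW}. In general, there are at most $(3g-3)r$ independent Goldman functions, where $r$ is the rank of the complexification of $G$, while an integrable system requires $(g-1)\dim G$ functions. This raises the following question.

\medskip
\emph{Can the Goldman functions be completed to a completely integrable system whose Hamiltonians are real polynomials in the holonomy?}
\medskip

The Goldman functions are superintegrable by a theorem of Arthamonov and Reshetikhin \cite{AR}. The question is thus an instance of the conjecture of Mishchenko and Fomenko \cite{MF} that a superintegrable system is completely integrable within the same class of functions. The class of functions matters. Smooth completions exist for soft reasons \cite{BJ}, and toric degenerations provide systems of continuous Hamiltonians on many projective varieties \cite{HK}, but neither method gives algebraic Hamiltonians.

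Two kinds of explicit systems are known in higher rank. On the $\mathrm{PGL}_n(\R)$-Hitchin component, Sun, Wienhard and Zhang \cite{SWZ} and Sun and Zhang \cite{SZ} constructed global Darboux coordinates, following \cite{Kim, CJK} for $n=3$. These are built from logarithms of projective invariants of real flags in positive position, so they are particular to that component. For complex groups of type $A$, Alekseev \cite{Al} obtained commuting functions by inserting a spectral parameter into the holonomies. Kenyon and Ovenhouse \cite{KO} obtained integrable systems from dimer models for $\GL_n(\C)$ and certain punctured surfaces, including the pair of pants, with generic prescribed eigenvalues. As far as we know, the question has remained open for $\SU(n)$ with general $n$, and for the orthogonal and symplectic groups.

The purpose of this article is to answer it for all the classical groups.

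\subsection{Statement of results}
From now on, $S$ is a compact, connected, oriented surface of negative Euler characteristic, possibly with boundary, and $G$ is one of
\[\GL_n(\C),\qquad \SL_n(\C),\qquad \SO_n(\C)\ (n\geq3),\qquad \Sp_n(\C)\ (n\text{ even}).\]
Fix an arbitrary conjugacy class for each boundary component. Let $X$ be the character variety of good representations with these boundary classes, see Section \ref{sec:char}. It is a complex symplectic manifold, whose dimension we denote by $2d$.

For $n\times n$ matrices $A$ and $B$, define the \emph{spectral polynomial}
\begin{equation}\label{eqn:F}
F_{A,B}(x,y,z):=\det\big(x+y(A+B)+zAB\big)=\sum_{i+j+k=n}c_{ijk}(A,B)\,x^iy^jz^k.
\end{equation}
Let $\Pmc$ be any pants decomposition of $S$. For each pair of pants $P$, let $A_P$, $B_P$ and $(A_PB_P)^{-1}$ be the holonomies of its three boundary loops. We call the $c_{ijk}(A_P,B_P)$ the \emph{spectral functions}, and we write $H$ for the map that has them as components.

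Our first result concerns the complex character variety.

\begin{thm}\label{thm:complex}
The spectral functions and the Goldman functions of $\Pmc$ all Poisson commute on $X$. Every irreducible component of every fiber of $H$ is a Lagrangian subvariety of $X$.
\end{thm}

Our second result is that the same system is compatible with every real form $G_\R$ of $G$. These are the groups $\GL_n(\R)$, $\GL_{n/2}(\mathbb H)$, $\mathrm U(p,q)$, their subgroups of determinant one, and $\SO(p,q)$, $\SO^*(n)$, $\Sp_n(\R)$, $\Sp(p,q)$. Let $X_\R$ be the corresponding real character variety, which has real dimension $2d$.

\begin{thm}\label{thm:real}
For every real form $G_\R$ of $G$, the following hold on $X_\R$.
\begin{enumerate}
\item The real and imaginary parts of the spectral functions and of the Goldman functions Poisson commute.
\item The map $H$ has rank $d$ outside a nowhere dense analytic subset.
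\item Every submanifold contained in a level set of $H$ is isotropic.
\end{enumerate}
In particular, every connected component of $X_\R$ carries a completely integrable system with polynomial Hamiltonians.
\end{thm}

This covers, for instance, the smooth loci of the spaces of maximal representations into $\Sp_n(\R)$ and of positive representations into $\SO(p,q)$. In the presence of compactness it has the following consequence.

\begin{cor}\label{cor:tori}
Let $Y$ be a compact connected component of $X_\R$, or let $Y=X_\R$ with $S$ closed and $G_\R$ compact and semisimple. Then an open subset of $Y$ of full measure is a union of level sets of $H|_Y$, each of which is a finite union of Lagrangian tori.
\end{cor}

The first case includes the moduli spaces of stable bundles of coprime rank and degree \cite{NS}, and those of stable parabolic bundles with generic weights \cite{MS}. For $\SU(n)$ we can list the Hamiltonians with no redundancy.

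\begin{cor}\label{cor:SU}
Let $S$ be closed and let $G_\R=\SU(n)$. Consider the functions $\tr\Lambda^m\rho(c)$, where $c\in\Pmc$ and $1\le m\le n-1$, and the functions $c_{ijk}(A_P,B_P)$, where $i,j,k\geq1$. These $(g-1)(n^2-1)$ functions are permuted by complex conjugation. Their real and imaginary parts define a completely integrable system $X_\R\to\R^{(g-1)(n^2-1)}$, all of whose level sets are isotropic.
\end{cor}

When $n=2$ this is the system of \cite{JW,We}. When $n=3$ there is one further function for each pair of pants, namely
\[c_{111}(A,B)=2\,\mathrm{Re}\big(\tr A^{-1}\tr B-\tr(A^{-1}B)\big).\]

\begin{remark}
Our construction does not apply to the exceptional groups. We make no claim that the Hamiltonian flows are complete when $G_\R$ is not compact. We also do not count Bohr-Sommerfeld fibers, as is done in \cite{JW} for $\SU(2)$.
\end{remark}

\subsection{Proof strategy for Theorem \ref{thm:complex}}
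The main point is that the fibers of $H$ are isotropic. For this we use the method by which Sun and Zhang \cite{SZ} compute the Goldman form. They represent a tangent vector by an explicit \emph{tangent cocycle}, obtained by differentiating the transitions between frames adapted to invariant flags, and evaluate the cup product on a triangulation. Where the cocycles preserve a common flag, only their diagonal parts contribute. The outcome is that the Goldman form has constant coefficients in the logarithms of the coordinates.

We prove a version of this last statement over an arbitrary differential field containing $\C$, with no assumption on the position of the flags (Proposition \ref{prop:log}). We then apply it to the matrices
\[1-s+sA_P\qquad\text{and}\qquad 1-s+sB_P,\]
which join the trivial representation of $\pi_1(P)$ at $s=0$ to the given one at $s=1$. Along a fiber of $H$, the contribution of $P$ to the Goldman form becomes an algebraic function of $s$. The cup product formula shows that its poles can only lie at values of $s$ that do not move along the fiber. The logarithmic formula excludes poles at such values. So the function is constant, and it vanishes at $s=0$.

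To prove that the spectral functions commute, we describe their Hamiltonian vector fields by cocycles concentrated on a system of barriers, again as in \cite{SZ}, and use the argument shift method. For $\GL_n(\C)$ this step is not new: the matrix $(A-t)(B-t)$ is the two-site case of Alekseev's transfer matrix \cite{Al}. What we add is a symmetry of the two-site case, Lemma \ref{lem:F}(3). It yields both the orthogonal and symplectic cases and the compatibility with the unitary groups.

Several other earlier ideas enter the proof. Fock and Goncharov \cite{FG} related the Goldman form to $K_2$, and the proof of Proposition \ref{prop:log} follows Matsumoto's use of the Bruhat decomposition \cite{Ma}; see also Mellit \cite{Me}. The forms in Section \ref{sec:cocycles} are those of quasi-Hamiltonian geometry \cite{AMM}. The study of a symplectic form through its poles in a spectral parameter is due to Krichever and Phong \cite{KP}. The statement that all fibers are Lagrangian is an analog of Laumon's theorem for the Hitchin system \cite{La}.

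Section \ref{sec:background} contains background and the identities for spectral polynomials, and Section \ref{sec:top} fixes the topological choices. We develop the tangent cocycles in Section \ref{sec:cocycles}. We prove isotropy in Section \ref{sec:isotropic} and commutativity in Section \ref{sec:commute}. The results above are deduced in Section \ref{sec:systems}.

\section{Features of character varieties and spectral polynomials}\label{sec:background}

In this section we state the standard facts about character varieties that we need, and record three identities for the polynomial \eqref{eqn:F}.

\subsection{Character varieties and the Goldman symplectic form}\label{sec:char}
Let $\Gamma=\pi_1(S)$, and let $R\subset\Hom(\Gamma,G)$ be the variety of representations that send each boundary loop into its prescribed conjugacy class. A representation is \emph{good} if its image lies in no proper parabolic subgroup of $G$ and its centralizer is the center of $G$. The good representations form an open set $R^{\rm good}\subset R$, and $X:=R^{\rm good}/G$.

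The trace form is non-degenerate on the Lie algebra $\gf\subset\mathfrak{gl}_n(\C)$ of $G$. All homology and cohomology groups below have coefficients twisted by $\Ad\circ\rho$, and coefficients are paired by the trace form. Let
\[\iota:H^1(S,\partial S;\gf)\to H^1(S;\gf)\]
be the natural map. We use the following facts, see \cite{Go84,GHJW,Si}.
\begin{itemize}
\item $X$ is a smooth variety, and $R^{\rm good}\to X$ is a principal bundle for the adjoint group of $G$.
\item Sending a variation $\dot\rho$ to the class of the group cocycle $\gamma\mapsto\dot\rho(\gamma)\rho(\gamma)^{-1}$ identifies $T_{[\rho]}X$ with the image of $\iota$.
\item The formula $\omega(\iota u,\iota v):=(u\cup v)[S,\partial S]$ defines an algebraic symplectic form on $X$, the \emph{Goldman symplectic form}.
\end{itemize}
A subvariety of $X$ is \emph{isotropic} if $\omega$ vanishes on its smooth locus. It is \emph{Lagrangian} if in addition it has pure dimension $d$.

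Every real form $G_\R$ is the fixed group of an involution of $G$ of one of the two types
\begin{equation}\label{eqn:real}
\text{(I)}\quad M\mapsto J\overline MJ^{-1},\qquad\qquad\text{(II)}\quad M\mapsto J\overline M^{-T}J^{-1},
\end{equation}
where $J\in\GL_n(\C)$ and $M^{-T}$ is the inverse transpose. Given boundary classes in $G_\R$, let $X_\R$ be the space of $G_\R$-conjugacy classes of representations into $G_\R$ that have these boundary classes and are good as representations into $G$. The same formulas, with the Lie algebra of $G_\R$ in place of $\gf$, make $X_\R$ a real-analytic symplectic manifold. The natural map $X_\R\to X$ identifies $T_{[\rho]}X_\R\otimes\C$ with $T_{[\rho]}X$, compatibly with $\omega$.

\subsection{Spectral polynomials}
The coefficients $c_{ijk}$ are invariant under simultaneous conjugation, and $c_{00n}(A,B)=\det(AB)$.

\begin{lem}\label{lem:F}\
\begin{enumerate}
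\item $F_{A,B}(t^2-\lambda,-t,1)=\det\big((A-t)(B-t)-\lambda\big)$.
\item $F_{A,B}=F_{B,A}$.
\item If $A$ and $B$ are invertible, then $c_{ijk}(A^{-T},B^{-T})=c_{kji}(A,B)/c_{00n}(A,B)$.
\end{enumerate}
\end{lem}

\begin{proof}
Expanding the product gives (1). Since $F_{A,B}$ is homogeneous, (1) determines it. Then (2) holds because $(A-t)(B-t)$ and $(B-t)(A-t)$ have the same characteristic polynomial. For (3), the transpose of the matrix that defines $F_{A^{-T},B^{-T}}(x,y,z)$ is
\[x+y(A^{-1}+B^{-1})+zB^{-1}A^{-1}=B^{-1}\big(xBA+y(A+B)+z\big)A^{-1}.\]
Its determinant is $F_{B,A}(z,y,x)/\det(AB)$, and we conclude by (2).
\end{proof}

\section{Topological constructions}\label{sec:top}

We need two auxiliary structures on $S$. A cell decomposition will be used to compute the symplectic form, and a system of barriers will be used to compute Poisson brackets.

\subsection{A cell decomposition of $S$}\label{sec:cells}
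Mark one point on each curve of $\Pmc$ and on each component of $\partial S$. Let $P$ be one of the pairs of pants obtained by cutting $S$ along $\Pmc$. Choose an interior point $o_P$, and join it to the marked points on the three boundary circles of $P$ by three arcs that meet only at $o_P$.

Cutting $P$ along these arcs gives a polygon with nine sides, the \emph{nonagon of $P$}. Its boundary is the concatenation of three loops based at $o_P$, each of which runs along an arc, around a boundary circle, and back along the arc. We denote their classes by $a_P$, $b_P$ and $(a_Pb_P)^{-1}$. After choosing a lift of $o_P$ to the universal cover $\widetilde S$, we regard them as elements of $\Gamma$, and we set
\[A_P:=\rho(a_P),\qquad B_P:=\rho(b_P).\]
The nonagons are the faces of a cell decomposition of $S$.

\subsection{Barrier systems}\label{sec:barriers}
The pair of pants $P$ deformation retracts onto a figure eight graph $\Theta_P$ in its interior, whose vertex is $o_P$ and whose oriented edges represent $a_P$ and $b_P$. We call these edges the \emph{barriers} of $P$. Since $a_P$, $b_P$ and $a_Pb_P$ are peripheral, the four half-edges occur around $o_P$ in the cyclic order
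\begin{equation}\label{eqn:order}
\text{start of }a_P,\quad\text{end of }a_P,\quad\text{start of }b_P,\quad\text{end of }b_P,
\end{equation}
for one of the two directions of rotation. The graphs $\Theta_P$ and the curves of $\Pmc$ are pairwise disjoint.

\section{Tangent cocycles for families of representations}\label{sec:cocycles}

This section has two goals. The first is to write the Goldman form, on a family with fixed eigenvalues along $\Pmc$, as a sum over the pairs of pants. The second is to show that each summand is logarithmic.

Throughout, $K$ is a field containing $\C$, equipped with two $\C$-linear derivations $\partial_1$ and $\partial_2$. An element of $K$ is \emph{constant} if both derivations kill it.

\subsection{Frames and the cup product}
A \emph{frame} is an element $\phi\in\GL_n(K)$. Set
\[\theta(\phi):=\big((\partial_1\phi)\phi^{-1},\,(\partial_2\phi)\phi^{-1}\big).\]
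On pairs of matrices we use the skew-symmetric, conjugation invariant pairing
\[\big\langle(\xi_1,\xi_2),(\eta_1,\eta_2)\big\rangle:=\tr(\xi_1\eta_2-\xi_2\eta_1).\]
For $M,N\in\GL_n(K)$ and $\lambda,\mu\in K^\times$, define
\[(M|N):=\big\langle M^{-1}\theta(M)M,\ \theta(N)\big\rangle,\qquad
\ell(\lambda,\mu):=\frac{\partial_1\lambda}{\lambda}\frac{\partial_2\mu}{\mu}-\frac{\partial_2\lambda}{\lambda}\frac{\partial_1\mu}{\mu}.\]
Note that $\theta(\phi M)=\theta(\phi)+\phi\,\theta(M)\phi^{-1}$. Hence, if $\theta_0,\theta_1,\theta_2$ are the values of $\theta$ on the frames $\phi$, $\phi M$, $\phi MN$, then
\begin{equation}\label{eqn:triangle}
(M|N)=\langle\theta_1-\theta_0,\theta_2-\theta_1\rangle=\langle\theta_0,\theta_1\rangle+\langle\theta_1,\theta_2\rangle+\langle\theta_2,\theta_0\rangle.
\end{equation}

\begin{lem}\label{lem:pairing}\
\begin{enumerate}
\item $(M|N)+(MN|Q)=(M|NQ)+(N|Q)$, and $(M|M^{-1})=0$.
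\item $(M|N)=0$ if $M$ or $N$ has constant entries, or if the entries of both lie in $\C(\lambda)$ for a single $\lambda\in K$.
\item If $M$ and $N$ are upper triangular, then $(M|N)=\sum_i\ell(M_{ii},N_{ii})$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{eqn:triangle}, and the first claim of (2) is clear. For the second, there are matrices $M'$ and $N'$ with $\partial_iM=(\partial_i\lambda)M'$ and $\partial_iN=(\partial_i\lambda)N'$ for $i=1,2$, so the two terms of the pairing cancel. Part (3) holds because the trace of a product of upper triangular matrices depends only on their diagonals.
\end{proof}

By Lemma \ref{lem:pairing}(1), the rule
\[(M,\alpha)(N,\beta):=\big(MN,\ \alpha+\beta+(M|N)\big)\]
makes $\widehat G:=\GL_n(K)\times K$ a central extension of $\GL_n(K)$ by the additive group $K$. Write $[M]:=(M,0)$, so that $[M]^{-1}=[M^{-1}]$. If $\phi_0,\dots,\phi_m=\phi_0$ are frames and $M_i=\phi_{i-1}^{-1}\phi_i$, then \eqref{eqn:triangle} gives
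\begin{equation}\label{eqn:polygon}
[M_1]\cdots[M_m]=\Big(1,\ \sum_{i=1}^m\big\langle\theta(\phi_{i-1}),\theta(\phi_i)\big\rangle\Big).
\end{equation}

Let $\Bor\subset\GL_n(K)$ be the group of upper triangular matrices and $W$ the group of permutation matrices. By Lemma \ref{lem:pairing}(2), $[w][M]=[wM]$ and $[M][w]=[Mw]$ for all $w\in W$.

\subsection{Isospectral matrices}
A matrix $M\in\GL_n(K)$ is \emph{isospectral} if all of its eigenvalues lie in $K$ and are constant. Such a matrix preserves a complete flag, so $M=kTk^{-1}$ with $T\in\Bor$. Define
\begin{equation}\label{eqn:hat}
\widehat M:=[k][T][k]^{-1}=\big(M,\varpi(M)\big),\qquad\varpi(M)=(k|T)+(kT|k^{-1}).
\end{equation}

\begin{lem}\label{lem:flag}
The element $\widehat M$ does not depend on the choice of $k$.
\end{lem}

\begin{proof}
Suppose that also $M=k'T'k'^{-1}$ with $T'\in\Bor$. By the Bruhat decomposition, $k'=kNwN'$ with $N,N'\in\Bor$ and $w\in W$. The matrices
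\[T_1:=N^{-1}TN\qquad\text{and}\qquad T_2:=w^{-1}T_1w=N'T'N'^{-1}\]
are upper triangular with constant diagonal, as are $T$ and $T'$. By Lemma \ref{lem:pairing}(3), $[T][N]=[TN]=[N][T_1]$, and likewise $[T_2][N']=[N'][T']$. Also $[T_1][w]=[w][T_2]$. Since $[k']$ and $[k][N][w][N']$ differ by a central element, the lemma follows.
\end{proof}

\begin{definition}\label{def:kappa}
If $A$, $B$ and $AB$ are isospectral, their \emph{pants term} is
\[\kappa(A,B):=\varpi(A)+\varpi(B)+(A|B)-\varpi(AB)\in K.\]
Equivalently, $\widehat A\,\widehat B\,\big(\widehat{AB}\big)^{-1}=(1,\kappa(A,B))$.
\end{definition}

Taking $k=1$ in \eqref{eqn:hat} shows that $\kappa(1,1)=0$.

\subsection{The Goldman form as a sum over pairs of pants}\label{sec:sum}
Let $Z\subset R^{\rm good}$ be an irreducible subvariety, and let $\F$ be an algebraic closure of its function field. There is a tautological representation $\rho:\Gamma\to\GL_n(\F)$. Any two rational vector fields $\partial_1,\partial_2$ on $Z$ extend uniquely to derivations of $\F$. We continue to write $\omega$ for the pullback of the Goldman form to $Z$.

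\begin{prop}\label{prop:sum}
Suppose that the characteristic polynomial of the holonomy of each curve of $\Pmc$ is constant on $Z$. Then there are signs $\epsilon_P$ such that
\[\omega(\partial_1,\partial_2)=\frac12\sum_P\epsilon_P\,\kappa(A_P,B_P).\]
\end{prop}

\begin{proof}
We assign a frame $\phi_v\in\GL_n(\F)$ to each vertex $v$ of the lifted cell decomposition of $\widetilde S$, so that $\phi_{\gamma v}=\rho(\gamma)\phi_v$. It is enough to choose one frame for each orbit.
\begin{itemize}
\item The chosen lift of $o_P$ receives the frame $1$.
\item Let $v$ lie on a lift of a curve of $\Pmc$ or of $\partial S$, and let $\gamma$ generate the stabilizer of that lift. Choose $\phi_v$ so that $\phi_v^{-1}\rho(\gamma)\phi_v$ is upper triangular. For a component of $\partial S$, choose it so that this matrix is also in $\GL_n(\C)$. This is possible because its conjugacy class is prescribed.
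\end{itemize}
Orient the edges of the cell decomposition of $S$, and subdivide it into a simplicial triangulation. A new vertex on an old edge receives the frame of the initial point of that edge. The other new vertices receive arbitrary frames, equivariantly. All these frames are algebraic functions on $Z$, so near a general point we may regard them as holomorphic functions.

Define the \emph{tangent cocycles} $\nu=(\nu_1,\nu_2)$ on the oriented edges of $\widetilde S$ by
\[\nu(v,v'):=\theta(\phi_{v'})-\theta(\phi_v).\]
We have $\theta(\phi_{\gamma v})=\theta(\rho(\gamma))+\Ad\rho(\gamma)\,\theta(\phi_v)$. Hence $\nu_i$ is an equivariant cocycle, and it represents the class of $\gamma\mapsto(\partial_i\rho(\gamma))\rho(\gamma)^{-1}$. The frames along a lift of a boundary component differ by right multiplication by constant matrices, so $\nu_i$ vanishes on $\partial S$. The cocycles take values in $\mathfrak{gl}_n$ rather than $\gf$, but the inclusion $\gf\subset\mathfrak{gl}_n$ preserves the trace form, so $\omega(\partial_1,\partial_2)=(\nu_1\cup\nu_2)[S,\partial S]$. By skew-symmetry,
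\[2\,\omega(\partial_1,\partial_2)=\sum\big\langle\nu(v_0,v_1),\nu(v_1,v_2)\big\rangle.\]
Here the sum runs over one lift of each triangle. The summand is alternating in the vertices by \eqref{eqn:triangle}, so these may be listed in any positively oriented order.

Now sum over the triangles in a lift of the nonagon of $P$. By \eqref{eqn:triangle}, the interior edges cancel, and what remains is, up to sign, the sum in \eqref{eqn:polygon} for the nine frames at its corners. The successive transition matrices between these frames are
\[k_1,\ T_1,\ k_1^{-1},\quad k_2,\ T_2,\ k_2^{-1},\quad k_3,\ T_3,\ k_3^{-1},\]
where $T_i\in\Bor$, and the three matrices $k_iT_ik_i^{-1}$ are $A_P$, $B_P$ and $(A_PB_P)^{-1}$. These are isospectral by hypothesis. The product in \eqref{eqn:polygon} is therefore $(1,\kappa(A_P,B_P))$.
\end{proof}

\subsection{The pants term is logarithmic}
We return to a general field $K$. Let $\mathcal L\subset K$ be the additive group generated by the elements $\ell(\lambda,\mu)$ with $\lambda,\mu\in K^\times$. The next proposition is our substitute for the constant coefficient formula of \cite{SZ}.

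\begin{prop}\label{prop:log}
If $A$, $B$ and $AB$ are isospectral, then $\kappa(A,B)\in\mathcal L$.
\end{prop}

\begin{proof}
We work in the quotient group $\widehat G/\mathcal L$. By Lemma \ref{lem:pairing}(3), the map $T\mapsto[T]$ is a homomorphism from $\Bor$ to this group. Set
\[\mathcal E:=\big\{[T][w][T']:T,T'\in\Bor,\ w\in W\big\}\subset\widehat G/\mathcal L.\]

We claim that $\mathcal E$ is the subgroup generated by $[\Bor]$ and $[W]$. It is stable under left multiplication by $[\Bor]$. So it suffices to show that $[\sigma][T][w]\in\mathcal E$ whenever $\sigma$ is the transposition $(i,i+1)$, $T\in\Bor$ and $w\in W$.

Let $u(\lambda)$ be the elementary unipotent matrix with entry $\lambda$ in position $(i,i+1)$. Write $T=T_0u(\lambda)$, where the $(i,i+1)$ entry of $T_0\in\Bor$ is zero. Then $\sigma T_0\sigma\in\Bor$, and
\[[\sigma][T][w]=[\sigma T_0\sigma]\,[\sigma][u(\lambda)][w].\]

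{\bf Case 1: $w^{-1}u(\lambda)w\in\Bor$.} Then $[\sigma][u(\lambda)][w]=[\sigma w][w^{-1}u(\lambda)w]$, and we are done.

{\bf Case 2: $w^{-1}u(\lambda)w\notin\Bor$.} Then $\lambda\neq0$, and $w':=\sigma w$ satisfies $w'^{-1}u(\mu)w'\in\Bor$ for all $\mu$. The identity
\[\begin{pmatrix}1&0\\ \lambda&1\end{pmatrix}=\begin{pmatrix}1&\lambda^{-1}\\0&1\end{pmatrix}\begin{pmatrix}0&1\\1&0\end{pmatrix}\begin{pmatrix}\lambda&1\\0&-\lambda^{-1}\end{pmatrix}\]
shows that $\sigma u(\lambda)\sigma=u(\lambda^{-1})\sigma T_\lambda$ for some $T_\lambda\in\Bor$ with entries in $\C(\lambda)$. By Lemma \ref{lem:pairing}(2), this relation lifts factor by factor to $\widehat G$. Thus
\[[\sigma][u(\lambda)][w]=[u(\lambda^{-1})]\,[\sigma][T_\lambda][w'],\]
and $[\sigma][T_\lambda][w']\in\mathcal E$ by Case 1. This proves the claim.

The projection $\mathcal E\to\GL_n(K)$ is surjective by the Bruhat decomposition. It is also injective: if $TwT'=1$, then $w=1$ and $[T][T']=[1]$. By surjectivity, every $[k]$ differs from an element of $\mathcal E$ by a central element. Hence $\widehat M\in\mathcal E$ for every isospectral $M$. It follows that $\widehat A\,\widehat B\,(\widehat{AB})^{-1}$ is an element of $\mathcal E$ that projects to $1$, so it is trivial in $\widehat G/\mathcal L$.
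\end{proof}

\section{The level sets of $H$ are isotropic}\label{sec:isotropic}

In this section we apply the results of Section \ref{sec:cocycles} with a spectral parameter to prove the following theorem.

\begin{thm}\label{thm:isotropic}
Every irreducible subvariety of $X$ on which $H$ is constant is isotropic.
\end{thm}

\begin{proof}
Let $Z\subset R^{\rm good}$ be the preimage of the subvariety, which is irreducible because $G$ is connected. Let $\F$, $\partial_1$ and $\partial_2$ be as in Section \ref{sec:sum}. Fix a pair of pants $P$, and write $A=A_P$ and $B=B_P$. By hypothesis, $F_{A,B}$ has coefficients in $\C$. Since
\[F_{A,B}(t^2,-t,1)=\det(A-t)\det(B-t),\qquad F_{A,B}(-t,0,1)=\det(AB-t),\]
the eigenvalues of $A$, $B$ and $AB$ lie in $\C$. So Proposition \ref{prop:sum} applies, and it suffices to prove that $\kappa(A,B)=0$.

{\bf Step 1: The spectral parameter.} Let $s$ be an indeterminate, and set
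\[A_s:=1-s+sA,\qquad B_s:=1-s+sB.\]
The characteristic polynomial
\[\det(A_sB_s-\lambda)=F_{A,B}\big((1-s)^2-\lambda,\ s(1-s),\ s^2\big)\]
lies in $\C[s,\lambda]$. In particular, $\delta(s):=\det(A_sB_s)$ lies in $\C[s]$, and it is non-zero at $s=0$ and $s=1$. Let $\Sigma$ be the smooth projective complex curve whose function field is the splitting field of this characteristic polynomial over $\C(s)$. Let $\Sigma_\F$ be its base change to $\F$, and let $K$ be the function field of $\Sigma_\F$. Extend $\partial_1$ and $\partial_2$ to $K$ so that they kill $\C(\Sigma)$. Then $A_s$, $B_s$ and $A_sB_s$ are isospectral elements of $\GL_n(K)$, so we may define
\[\kappa_s:=\kappa(A_s,B_s)\in K.\]

Let $\Omc_p\subset K$ be the local ring of a closed point $p$ of $\Sigma_\F$. It is a localization of $\F\otimes_\C\C[U]$ for an affine open set $U\subset\Sigma$, so both derivations preserve $\Omc_p$. We call $p$ \emph{fixed} if $s(p)\in\C\cup\{\infty\}$. A fixed point comes from a complex point of $\Sigma$, so it has a uniformizer $\pi\in\C(\Sigma)$, and $\partial_1\pi=\partial_2\pi=0$.

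{\bf Step 2: $\kappa_s$ is regular at $p$ if $s(p)\neq\infty$ and $\delta(s(p))\neq0$.} In this case $A_s$, $B_s$ and $A_sB_s$ lie in $\GL_n(\Omc_p)$. Let $M$ be one of them. Since $\Omc_p$ is a discrete valuation ring, an $M$-invariant complete flag in $K^n$ meets $\Omc_p^n$ in a flag of free direct summands. So we may write $M=kTk^{-1}$ with $k,T\in\GL_n(\Omc_p)$ and $T$ upper triangular. By \eqref{eqn:hat} and Lemma \ref{lem:flag}, every term in Definition \ref{def:kappa} lies in $\Omc_p$.

{\bf Step 3: $\kappa_s$ is regular at all other points.} Any other point $p$ is fixed, because $\delta$ is a non-zero polynomial over $\C$. Every $\lambda\in K^\times$ is of the form $\pi^m\lambda_0$ with $\lambda_0\in\Omc_p^\times$, and
\[\partial_i\lambda/\lambda=\partial_i\lambda_0/\lambda_0\in\Omc_p.\]
Hence $\mathcal L\subset\Omc_p$, and $\kappa_s\in\Omc_p$ by Proposition \ref{prop:log}.

{\bf Step 4: Evaluation.} By Steps 2 and 3, $\kappa_s$ is a regular function on the projective curve $\Sigma_\F$, so it lies in $\F$. Let $p$ be a point with $s(p)\in\{0,1\}$. It is fixed, so evaluation at $p$ commutes with $\partial_1$ and $\partial_2$. It also satisfies the hypothesis of Step 2. Evaluating the triangularizations from that step at $p$, and using Lemma \ref{lem:flag} over $\F$, we obtain $\kappa_s(p)=\kappa\big(A_s(p),B_s(p)\big)$. Comparing $s(p)=1$ with $s(p)=0$ gives
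\[\kappa(A,B)=\kappa(1,1)=0.\qedhere\]
\end{proof}

\section{The spectral functions Poisson commute}\label{sec:commute}

We now describe the Hamiltonian vector fields of functions supported on a pair of pants, and compute their pairings. Let $\mathcal A$ be the $\C$-algebra generated by the Goldman functions of $\Pmc$ (for regular class functions on $G$), the spectral functions, and the functions $1/c_{00n}(A_P,B_P)$.

\subsection{Labellings of the barriers}
Let $f$ be a conjugation invariant regular function on $G\times G$, and let $\rho\in R$. Write $(A,B)=(A_P,B_P)$, and define $w_1,\dots,w_4\in\gf$ by
\[df(\xi A,\eta B)=\tr(\xi w_1)+\tr(\eta w_3)\quad(\xi,\eta\in\gf),\]
\[w_2=-A^{-1}w_1A,\qquad w_4=-B^{-1}w_3B.\]
Invariance of $f$ gives $w_1+w_2+w_3+w_4=0$. Label the barriers $a_P$ and $b_P$ by the flat sections with initial values $w_1$ and $w_3$. Then $w_1,\dots,w_4$ are the labels of the half-edges \eqref{eqn:order}, each oriented away from $o_P$. So the labelled graph is a cycle, and its class in $H_1(S;\gf)=H^1(S;\gf)^*$ is the differential of $\rho\mapsto f(A_P,B_P)$. In the same way, the differential of a Goldman function is a cycle supported on its curve.

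The Poincar\'e dual of such a cycle is the class in $H^1(S,\partial S;\gf)$ of the cocycle that adds up, with signs, the labels crossed by a transverse path. By the definition of $\omega$, its image under $\iota$ is the Hamiltonian vector field, up to a universal sign. Hence the Poisson bracket of two such functions is, up to sign, the intersection number of their cycles; compare \cite{Go86,CFW}. The next lemma is a form of the Fock-Rosly formula \cite{FR}.

\begin{lem}\label{lem:intersection}
The intersection number of two cycles on $\Theta_P$ with labels $w_i$ and $w_i'$ is
\[\pm\tfrac12\tr\big((w_1+w_2)(w_2'+w_3')-(w_2+w_3)(w_1'+w_2')\big).\]
\end{lem}

\begin{proof}
Move the vertex of the second cycle into the sector between the fourth and first half-edges, and push each of its edges slightly to one side. Let its $j$-th half-edge reach its new position by turning around $o_P$ in the direction of \eqref{eqn:order}. On the way it crosses the half-edges $1,\dots,j-1$ of the first cycle. It also crosses the $j$-th for exactly one of the two ends of each barrier. All crossings have the same sign, and $\tr(w_iw_i')$ is the same at both ends of a barrier. So the intersection number is, up to sign,
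\[\sum_{i<j}\tr(w_iw_j')+\frac12\sum_i\tr(w_iw_i')=\frac12\sum_{i<j}\tr(w_iw_j'-w_jw_i'),\]
where we used $\sum_iw_i=0$. Eliminating $w_4$ and $w_4'$ gives the stated formula.
\end{proof}

\subsection{The computation for $\GL_n(\C)$}
For an invariant regular function $f$ on $\GL_n(\C)^2$, write $df=\tr(U\,dA)+\tr(V\,dB)$. Its labels are $(AU,-UA,BV,-VB)$, and $[A,U]+[B,V]=0$. For $t\in\C$, set
\[D_f:=[A,U],\qquad E_f(t):=(B-t)V-U(A-t)=V(B-t)-(A-t)U,\]
and define the skew-symmetric biderivation
\[\{f,f'\}_t:=\tfrac12\tr\big(D_fE_{f'}(t)-E_f(t)D_{f'}\big).\]
This is an affine function of $t$, and $\{f,f'\}_0$ is the expression in Lemma \ref{lem:intersection}.

\begin{lem}\label{lem:shift}
We have $\{c_{ijk},c_{i'j'k'}\}_0=0$ for all indices.
\end{lem}

\begin{proof}
Fix $t\in\C$ and $m\geq1$. Write $a=A-t$ and $b=B-t$, and let $f=f_{t,m}:=\tr\big((ab)^m\big)$. Then $U=m\,b(ab)^{m-1}$ and $V=m(ab)^{m-1}a$, so
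\[E_f(t)=0,\qquad D_f=m\big((ab)^m-(ba)^m\big).\]
For any invariant $f'$, the two expressions for $E_{f'}(t)$ give
\begin{align*}
\tr\big((ab)^mE_{f'}(t)\big)&=\tr\big((ab)^m(V'b-aU')\big)\\
&=\tr\big((ba)^m(bV'-U'a)\big)=\tr\big((ba)^mE_{f'}(t)\big).
\end{align*}
Therefore $\{f_{t,m},f'\}_t=0$ for every $f'$.

If $t\neq t'$, the affine function $\tau\mapsto\{f_{t,m},f_{t',m'}\}_\tau$ vanishes at both $t$ and $t'$, so it vanishes at $0$. By continuity the same holds when $t=t'$. By Lemma \ref{lem:F}(1), each value $F_{A,B}(x,y,1)$ is a polynomial in the functions $f_{-y,m}$. Each $c_{ijk}$ is a linear combination of such values, so the lemma follows from the Leibniz rule.
\end{proof}

\subsection{The other classical groups}

\begin{thm}\label{thm:commute}
For every $\rho\in R$, the differentials of any two elements of $\mathcal A$ have intersection number zero in $H_1(S;\gf)$. In particular, $\mathcal A$ is Poisson commutative on $X$.
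\end{thm}

\begin{proof}
The graphs $\Theta_P$ and the curves of $\Pmc$ are pairwise disjoint, and each curve can be pushed off itself. By the Leibniz rule, it remains to treat two spectral functions of the same pair of pants. For $G=\GL_n(\C)$, this is Lemma \ref{lem:shift}.

For $G=\SL_n(\C)$, the labels are the traceless parts of the labels for $\GL_n(\C)$. Passing to traceless parts leaves the traceless matrix $w_1+w_2$ unchanged and changes $w_2+w_3$ by a scalar. So the expression in Lemma \ref{lem:intersection} does not change.

If $G$ is orthogonal or symplectic, it is the identity component of the fixed group of an involution $\vartheta(M)=JM^{-T}J^{-1}$ of $\GL_n(\C)$. The derivative of $\vartheta$ preserves the trace form and has fixed space $\gf$. By Lemma \ref{lem:F}(3), the function
\[\widetilde c_{ijk}:=\frac12\Big(c_{ijk}+\frac{c_{kji}}{c_{00n}}\Big)\]
is the average of $c_{ijk}$ and $c_{ijk}\circ(\vartheta\times\vartheta)$. It thus agrees with $c_{ijk}$ on $G\times G$. Since it is invariant under $\vartheta\times\vartheta$, its labels for $\GL_n(\C)$ at a point of $G\times G$ lie in $\gf$. They are therefore the labels of $c_{ijk}$ for $G$. Finally, $\{\widetilde c_{ijk},\widetilde c_{i'j'k'}\}_0=0$ by Lemma \ref{lem:shift} and the Leibniz rule.
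\end{proof}

\section{Integrable systems on complex and real character varieties}\label{sec:systems}

We now combine Theorems \ref{thm:isotropic} and \ref{thm:commute} to prove the results stated in the introduction.

\subsection{The complex character variety}

\begin{proof}[Proof of Theorem \ref{thm:complex}]
The first statement is part of Theorem \ref{thm:commute}. It implies that $H$ has rank at most $d$ everywhere, so the image of $H$ has dimension at most $d$. Hence every irreducible component of a fiber has dimension at least $d$. By Theorem \ref{thm:isotropic} such a component is isotropic, so it is Lagrangian.
\end{proof}

It follows that the image under $H$ of each connected component of $X$ has dimension exactly $d$. Thus $H$ has rank $d$ on a Zariski dense open subset of $X$.

\subsection{Real forms}

\begin{proof}[Proof of Theorem \ref{thm:real}]
Let $A,B\in G_\R$. For an involution of type (I) in \eqref{eqn:real}, the pair $(\overline A,\overline B)$ is conjugate to $(A,B)$, so $c_{ijk}(A,B)$ is real. For type (II), it is conjugate to $(A^{-T},B^{-T})$, so Lemma \ref{lem:F}(3) gives
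\begin{equation}\label{eqn:conj}
\overline{c_{ijk}(A,B)}=c_{kji}(A,B)/c_{00n}(A,B).
\end{equation}
Also, on $G_\R$, the complex conjugate of a regular class function is the restriction of a regular class function. So the real and imaginary parts of the spectral and Goldman functions are restrictions to $X_\R$ of elements of $\mathcal A$. Since $T_{[\rho]}X$ is the complexification of $T_{[\rho]}X_\R$ as a symplectic vector space, (1) follows from Theorem \ref{thm:commute}.

For the same reason, and by \eqref{eqn:conj}, the real rank of $H$ at a point of $X_\R$ equals its complex rank at the corresponding point of $X$. Locally, $X_\R$ is a totally real submanifold of $X$ of maximal dimension. So no non-empty open subset of $X_\R$ maps into a nowhere dense complex subvariety of $X$. This proves (2). As $X$ has finitely many components, the same argument shows that $d$ general real linear combinations of the real and imaginary parts of the spectral functions are independent on a dense open subset of $X_\R$.

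For (3), partition the complex fiber of $H$ into finitely many smooth irreducible locally closed subvarieties. Each is isotropic by Theorem \ref{thm:isotropic}. A submanifold of the real level set has a dense open subset that maps locally into one of them. Thus $\omega$ vanishes on that subset, and on the whole submanifold by continuity.
\end{proof}

\subsection{Liouville tori}

\begin{proof}[Proof of Corollary \ref{cor:tori}]
We first find a compact semi-algebraic set $\Delta$ of dimension less than $d$ such that every level set of $H|_Y$ over a point outside $\Delta$ is compact and consists of points where $H$ has rank $d$. If $Y$ is compact, let $\Delta$ be the image of the set where the rank is less than $d$.

Now suppose that $S$ is closed and that $G_\R$ is compact and semisimple, with Lie algebra $\mathfrak k$. Then $d=(g-1)\dim\mathfrak k$. Let $\rho\in\Hom(\Gamma,G_\R)$ be a representation that is not good. Its centralizer in $G_\R$ is larger than the center, so the subalgebra $\mathfrak l\subset\mathfrak k$ fixed by this centralizer is proper. The labels of a real invariant function are fixed by the centralizer, so they lie in $\mathfrak l$. By Theorem \ref{thm:commute}, the differentials of the real and imaginary parts of $H$ span an isotropic subspace of $H_1(S;\mathfrak l)$. The intersection form on this space is non-degenerate, so the rank of $H$ at $\rho$ is at most
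\[\tfrac12\dim H_1(S;\mathfrak l)=(g-1)\dim\mathfrak l+\dim\mathfrak z,\qquad\mathfrak z:=H^0(S;\mathfrak l).\]
The algebra $\mathfrak z$ lies in the Lie algebra of the centralizer, so it is central in $\mathfrak l$. Since $\mathfrak k$ has trivial center, $\mathfrak z$ acts faithfully on $\mathfrak l^\perp\neq0$ by commuting skew-symmetric maps. Hence $\dim\mathfrak z\le\frac12\dim\mathfrak l^\perp$, and the rank of $H$ at $\rho$ is less than $d$.

Let $C\subset\Hom(\Gamma,G_\R)$ be the complement of the set of good representations at which $H$ has rank $d$. It is compact and semi-algebraic, and $H$ has rank less than $d$ on each of its smooth strata. We take $\Delta:=H(C)$.

In both cases, $Y\setminus H^{-1}(\Delta)$ is open, and it has full measure by Theorem \ref{thm:real}(2). Let $N$ be a connected component of a level set in this open set. It is a compact Lagrangian submanifold. By the constant rank theorem, the image of $dH$ is constant along $N$, so some $d$ real components of $H$ are independent along all of $N$. Their Hamiltonian vector fields commute and trivialize $TN$, so $N$ is a torus.
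\end{proof}

\subsection{Explicit Hamiltonians for $\SU(n)$}

\begin{proof}[Proof of Corollary \ref{cor:SU}]
Let $h$ be the map whose components are the listed functions. Their number is
\[(3g-3)(n-1)+(2g-2)\frac{(n-1)(n-2)}2=(g-1)(n^2-1)=d.\]
On $\SU(n)$, complex conjugation exchanges $\tr\Lambda^m$ with $\tr\Lambda^{n-m}$, and by \eqref{eqn:conj} it exchanges $c_{ijk}$ with $c_{kji}$. So $h$ takes values in a real vector space of dimension $d$. By Theorem \ref{thm:real}, it remains only to show that $H$ is a polynomial function of $h$.

The restrictions of $F_{A_P,B_P}$ to the line $y=0$ and to the conic $y^2=xz$ are given by the characteristic polynomials of $A_PB_P$, $A_P$ and $B_P$. So it suffices to show that a form $F$ of degree $n$ is determined linearly by these two restrictions and by its coefficients with $i,j,k\geq1$.

Suppose that all these data vanish. Then $F=y(y^2-xz)Q$ for some form $Q$. If $Q\neq0$, choose a monomial of $Q$ with the least power of $y$. Its product with $xyz$ occurs in $F$ with non-zero coefficient, which is a contradiction. Thus $F=0$.
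\end{proof}

\end{document}
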